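\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\tH}{\tilde{H}}
\newcommand{\pdim}{\operatorname{pdim}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\rank}{\operatorname{rank}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Betti tables of random edge ideals, one vertex at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I_G \subseteq R = \kk[x_1,\dots,x_n]$ be the coedge ideal of a random graph $G \sim G(n,n^{-\alpha})$, where $1/(d+1)<\alpha<1/d$. Dochtermann and Newman proved that with high probability $R/I_G$ has regularity $d+1$ and, if $\kk=\Q$, projective dimension $n-(d+1)$. We give short, self-contained proofs of both statements, based on the Mayer--Vietoris sequence for adding one vertex. They use no collapsibility, strong connectivity, nerve theorem or spectral estimate. They also work over every field, which strengthens the second statement. A brief extension to integer coefficients proves Kahle's bouquet of spheres conjecture.
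\end{abstract}

\maketitle

\section{Introduction}

Fix a field $\kk$ and write $R=\kk[x_1,\dots,x_n]$. The graded Betti numbers of a quotient $R/I$ are displayed in its \emph{Betti table}, which has $\beta_{i,i+k}(R/I)$ in column $i$ and row $k$. The index of the last nonzero row is the \emph{regularity} of $R/I$, and the index of the last nonzero column is its \emph{projective dimension}.

We are concerned with these two numbers for random quadratic monomial ideals. The \emph{coedge ideal} $I_G$ of a graph $G$ on $[n]$ is generated by the products $x_ux_v$ over all pairs of distinct nonadjacent vertices. It is the Stanley--Reisner ideal of the clique complex of $G$. We take $G$ to be the Erd\H{o}s--R\'enyi graph $G(n,p)$, and denote its clique complex by $\Delta(n,p)$. An event holds \emph{with high probability} (w.h.p.) if its probability tends to $1$ as $n\to\infty$.

Erman and Yang \cite{EY} used this model to study asymptotic syzygies. For $p=n^{-\alpha}$ with $1/(d+1)<\alpha<1/d$ they showed that the regularity is at least $d+1$, and they asked whether equality holds. Dochtermann and Newman \cite{DN} proved that it does, and they also found the projective dimension over $\Q$. Their proofs draw on several substantial theorems about random clique complexes. The purpose of this paper is to prove their results directly.

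\subsection{Our results}

We begin with the regularity theorem of \cite{DN}.

\begin{theorem}[Dochtermann--Newman]\label{thm:reg}
Fix an integer $d\ge1$ and $\alpha\in(1/(d+1),1/d)$, and let $G\sim G(n,n^{-\alpha})$. Over any field $\kk$, w.h.p.
\[\reg(R/I_G)=d+1.\]
\end{theorem}

In \cite{DN} the upper bound comes from Malen's collapsibility theorem \cite{Malen}, and the lower bound from a theorem of Kahle \cite{K14}. The shortest earlier route we know is to observe that Kahle's argument in \cite[Section 5]{K09}, on which Malen builds, applies to all induced subcomplexes at once. That argument splits cycles into strongly connected pieces, orders the facets of a piece to count its edges, and modifies cycles inside vertex links to bound their degrees. We replace all of this by one induction that counts vertices and edges (Lemma \ref{lem:witness}). No chains or auxiliary subcomplexes appear in it.

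The companion theorem describes the last column of the table.

\begin{theorem}\label{thm:pdim}
Let $d$, $\alpha$ and $G$ be as in Theorem \ref{thm:reg}. Over any field $\kk$, w.h.p.
\[\pdim(R/I_G)=n-(d+1).\]
\end{theorem}

Dochtermann and Newman prove this for $\kk=\Q$ using Garland's method \cite{Garland} and the spectral gap theorem of Hoffman, Kahle and Paquette \cite{HKPgap}. For other fields they obtain $n-(d+1)\le\pdim(R/I_G)\le n-d/2$ by a second argument, which rests on Kahle's use of the nerve theorem in \cite{K09}. We replace both by one elementary observation: a new vertex kills on average a fraction at least $(p/2)^{k+1}$ of the homology in degree $k<d$, up to a negligible error.

A nonzero entry of the Betti table is \emph{extremal} if every other entry weakly below and weakly to the right of it is zero. The following is proved in \cite{DN} for $\kk=\Q$.

\begin{corollary}\label{cor:depth}
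Let $d$, $\alpha$ and $G$ be as in Theorem \ref{thm:reg}. Over any field, w.h.p.\ $R/I_G$ has depth $d+1$, and its only extremal Betti number is $\beta_{n-(d+1),n}$.
\end{corollary}

The remaining theorem of \cite{DN} concerns the normalized Betti numbers $\overline\beta_{i,j}=\beta_{i,j}/\binom nj$ over $\Q$. It too follows from our lemmas, for every field.

\begin{theorem}\label{thm:rows}
Fix $\alpha>0$, $\gamma\in(0,1)$ and an integer $k\ge1$. Let $G\sim G(n,n^{-\alpha})$ and $i=\lfloor n^\gamma\rfloor$. Over any field, $\overline\beta_{i,i+k}(R/I_G)$ tends in probability to $\infty$ if $(k-1)\alpha<\gamma<k\alpha$, and to $0$ if $\gamma\notin[(k-1)\alpha,k\alpha]$.
\end{theorem}

Several ingredients come from earlier work. The minimum degree bound $2k$, the division into small and large configurations, and the use of face counts to produce homology are all in \cite{K09}. Comparing a graph with the deletion and the link of a vertex is a standard way to bound regularity; see \cite{BC,DHS}. Lemma \ref{lem:span} is an instance of the classical acyclic carrier construction. Exposing edges in two rounds is also standard, and was applied to $H_1(\Delta(n,p);\Z/2)$ by DeMarco, Hamm and Kahn \cite{DHK}. The argument closest in spirit to our proof of Theorem \ref{thm:pdim} is that of Hoffman, Kahle and Paquette \cite{HKPint}, who follow the dimension of homology as faces are added to a Linial--Meshulam complex. What we believe to be new is the induction in Lemma \ref{lem:witness} and the contraction estimate \eqref{eq:contract}.

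Section \ref{sec:prelim} collects the background and proves the nonvanishing statement behind both lower bounds. Theorem \ref{thm:reg} is proved in Section \ref{sec:reg}, and Theorem \ref{thm:pdim} and Corollary \ref{cor:depth} in Section \ref{sec:pdim}. The only outside results used for the two theorems are Hochster's formula, the Mayer--Vietoris sequence, and the inequalities of Markov and Chernoff. The last two sections are supplements: Section \ref{sec:rows} proves Theorem \ref{thm:rows}, and Section \ref{sec:further} treats integer coefficients.

\section{Definitions and preliminaries}\label{sec:prelim}

\subsection{Hochster's formula and the invariants}

Let $G$ be a graph on $[n]$, and let $N(v)$ denote the set of neighbors of a vertex $v$. For $W\subseteq[n]$ we write $G[W]$ for the induced subgraph and $e(W)$ for its number of edges. The clique complex $\Delta(W)$ has the cliques of $G[W]$ as its faces, including the empty clique. For $k\ge-1$ we abbreviate
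\[\tH_k(W)=\tH_k(\Delta(W);\kk),\qquad b_k(W)=\dim_\kk\tH_k(W).\]
Thus $b_k(W)\le n^{k+1}$, and $b_{-1}(W)=0$ unless $W$ is empty.

Hochster's formula \cite[Corollary 5.12]{MS} states that $\beta_{i,j}(R/I_G)=\sum_{|W|=j}b_{j-i-1}(W)$. Consequently
\begin{equation}\label{eq:hochster}
\begin{aligned}
\reg(R/I_G)&=\max\{k+1 : b_k(W)>0\},\\
\pdim(R/I_G)&=\max\{|W|-k-1 : b_k(W)>0\},
\end{aligned}
\end{equation}
where both maxima run over all $k\ge-1$ and $W\subseteq[n]$.

\subsection{Adding a vertex}

Let $v\in W$ and $N=N(v)\cap W$. The complex $\Delta(W)$ is obtained from $\Delta(W\setminus v)$ by attaching a cone over $\Delta(N)$. The Mayer--Vietoris sequence therefore contains the exact segment
\begin{equation}\label{eq:mv}
\tH_k(N)\xrightarrow{\ \iota\ }\tH_k(W\setminus v)\longrightarrow\tH_k(W)\longrightarrow\tH_{k-1}(N),
\end{equation}
where $\iota$ is induced by inclusion. Taking dimensions gives
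\begin{equation}\label{eq:step}
b_k(W)\le b_k(W\setminus v)-\rank\iota+b_{k-1}(N).
\end{equation}

\subsection{Random clique complexes}

All asymptotics are for $n\to\infty$, and $m=m(n)\le n$ and $p=p(n)$ may depend on $n$. We write $f=\omega(g)$ if $f/g\to\infty$. A quantity is \emph{negligible} if it is $O(n^{-M})$ for every constant $M$. Chernoff's inequality \cite[Theorem 2.1]{JLR} shows that a binomial variable with mean $\mu$ is at most $\mu/2$ with probability at most $e^{-\mu/8}$. This is negligible when $\mu=\omega(\log n)$.

The next lemma is a version of \cite[Theorem 3.8]{K09}. In this form it needs no variance computation.

\begin{lemma}\label{lem:nonzero}
Fix $k\ge0$. If $mp^k=\omega(\log n)$ and $mp^{k+1}\to0$, then for $G\sim G(m,p)$ we have $b_k([m])\to\infty$ in probability.
\end{lemma}

\begin{proof}
Let $f_j$ be the number of $j$-dimensional faces and let $\mu_j=\E f_j$. Then $\mu_{-1}=1$ and $\mu_j/\mu_{j-1}=(m-j)p^j/(j+1)$, so $\mu_k\to\infty$ and $\mu_{k-1}+\mu_{k+1}=o(\mu_k)$. By Chernoff's inequality, w.h.p.\ every set of $j\le k$ vertices has at least $(m-j)p^j/2$ common neighbors. Choosing the vertices of a clique in succession then gives $f_k\ge2^{-k-1}\mu_k$. By Markov's inequality, w.h.p.\ $f_{k-1}+f_{k+1}\le2^{-k-2}\mu_k$. Hence w.h.p.\ $b_k([m])\ge f_k-f_{k-1}-f_{k+1}\ge2^{-k-2}\mu_k$.
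\end{proof}

\section{Regularity}\label{sec:reg}

To prove Theorem \ref{thm:reg} we must exclude homology above degree $d$ from every induced subcomplex. We show that such homology forces a subgraph of bounded size that is too dense to occur.

Fix an integer $L\ge2$. For $k\ge0$, call a set $S$ of vertices
\begin{itemize}
\item a \emph{small $k$-witness} if $|S|\le L$, and $G[S]$ has minimum degree at least $2k$ and is not complete;
\item a \emph{large $k$-witness} if $L<|S|\le2L+k$ and $e(S)\ge k|S|-k^2$.
\end{itemize}
A small $k$-witness has at least $2k+2$ vertices, because one of its vertices has a non-neighbor in it as well as $2k$ neighbors. Also, for $k\ge1$,
\begin{equation}\label{eq:cone}
\text{if $S\subseteq N(v)$ is a large $(k-1)$-witness, then $S\cup\{v\}$ is a large $k$-witness,}
\end{equation}
since $e(S\cup\{v\})=e(S)+|S|\ge k|S|-(k-1)^2\ge k(|S|+1)-k^2$.

\begin{lemma}\label{lem:witness}
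Let $G$ be any graph and let $j\ge k\ge0$. If $b_j(W)>0$, then $W$ contains a small or large $k$-witness.
\end{lemma}

\begin{proof}
We induct on $k$. The set $W$ is not a clique, and two nonadjacent vertices form a small $0$-witness. So let $k\ge1$, and assume that $W$ is minimal with $b_j(W)>0$. For every $v\in W$, inequality \eqref{eq:step} gives $b_{j-1}(N(v)\cap W)>0$, so $N(v)\cap W$ contains a $(k-1)$-witness $S_v$. By \eqref{eq:cone} we may assume that every $S_v$ is small.

Choose a maximal nonempty set $S\subseteq W$ with $|S|\le L$ and $e(S)\ge k|S|-k$; a single vertex satisfies both conditions. Let $v\in S$ and $T=S_v\setminus S$. There are $|T|$ edges from $v$ to $T$. At least $(k-1)|T|$ edges of $G[S_v]$ meet $T$, since this graph has minimum degree at least $2(k-1)$. Therefore
\[e(S\cup T)\ge e(S)+k|T|\ge k|S\cup T|-k.\]
If $T\neq\emptyset$ for some $v\in S$, then $L<|S\cup T|\le2L$ by maximality, and $S\cup T$ is a large $k$-witness. Otherwise $S_v\subseteq S$ for all $v\in S$. Then $G[S]$ is not complete, and each $v\in S$ has at least $|S_v|\ge2k$ neighbors in $S$. So $S$ is a small $k$-witness.
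\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Put $k=d+1$. Since $\alpha k>1$, we can choose $L$ so large that $\rho=k-k^2/L$ satisfies $\alpha\rho>1$. A $k$-witness $S$ of either kind has $e(S)\ge\rho|S|$. There are at most $2^{s^2}$ graphs on a given set of $s$ vertices, so $G$ contains a $k$-witness with probability at most
\[\sum_{s=2}^{2L+k}2^{s^2}n^{(1-\alpha\rho)s}=o(1).\]
By Lemma \ref{lem:witness}, w.h.p.\ $b_j(W)=0$ for all $j>d$ and all $W\subseteq[n]$. By Lemma \ref{lem:nonzero}, w.h.p.\ $b_d([n])>0$. Now \eqref{eq:hochster} gives $\reg(R/I_G)=d+1$.
\end{proof}

\section{Projective dimension, depth, and extremal Betti numbers}\label{sec:pdim}

For Theorem \ref{thm:pdim} we must exclude homology below degree $d$ from the induced subcomplexes that omit only a few vertices. We do so with the following estimate.

\begin{theorem}\label{thm:vanish}
Fix $k\ge-1$ and a field $\kk$. If $m\le n$ and $mp^{k+1}=\omega(\log n)$, then for $G\sim G(m,p)$ the expectation $\E\,b_k([m])$ is negligible.
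\end{theorem}

By Markov's inequality the probability that $b_k([m])>0$ is then negligible too. These bounds are automatically uniform over any range $m_0\le m\le n$ with $m_0p^{k+1}=\omega(\log n)$, since we may apply the theorem to the worst $m$ for each $n$.

\begin{proof}[Proof of Theorem \ref{thm:pdim}]
By Lemma \ref{lem:nonzero}, w.h.p.\ $b_d([n])>0$, and then $\pdim(R/I_G)\ge n-d-1$ by \eqref{eq:hochster}. A larger value requires a pair $(W,k)$ with $b_k(W)>0$ and $|W|-k-1\ge n-d$. This forces $|W|\ge n-d$ and $k\le d-1$. There are $O(n^d)$ such pairs, and each satisfies $|W|p^{k+1}\ge(n-d)n^{-\alpha d}=\omega(\log n)$. By Theorem \ref{thm:vanish} and a union bound, w.h.p.\ $b_k(W)=0$ for all of them.
\end{proof}

\subsection{Vanishing over an arbitrary field}

The idea behind Theorem \ref{thm:vanish} is visible for $k=1$. Suppose that $G[A]$ is connected and that every other vertex has a neighbor in $A$. Take a spanning tree of $G[A]$ and attach the other vertices to it as leaves. The fundamental cycles of this tree span the first homology, and each has at most two vertices outside $A$. So a new vertex that is already joined to all of $A$ needs at most two more edges to kill any one of these cycles. The next lemma provides such cycles in every degree.

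\begin{lemma}\label{lem:span}
Let $k\ge0$ and $A\subseteq W$. Suppose that $\tH_{|\tau|-1}(A\cup\tau)=0$ for every $\tau\subseteq W$ with $|\tau|\le k$. Then there are cycles $z_\sigma$ in $\Delta(A\cup\sigma)$, one for each $k$-dimensional face $\sigma$ of $\Delta(W)$, whose classes span $\tH_k(W)$.
\end{lemma}

\begin{proof}
We work in the augmented chain complex of $\Delta(W)$. We define a linear map $h$ on the faces $\tau$ with $|\tau|\le k$, in order of size and starting with the empty face, so that $h(\tau)$ is a chain in $\Delta(A\cup\tau)$ and
\[\partial h(\tau)=\tau-h(\partial\tau).\]
Suppose that $h$ is defined on the proper faces of a face $\tau$, and put $z_\tau=\tau-h(\partial\tau)$. This chain lies in $\Delta(A\cup\tau)$. It is a cycle, because $\partial h(\partial\tau)=\partial\tau-h(\partial\partial\tau)=\partial\tau$. If $|\tau|\le k$, the hypothesis lets us choose $h(\tau)$ in $\Delta(A\cup\tau)$ with boundary $z_\tau$.

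This defines $z_\sigma$ for all $k$-dimensional faces $\sigma$. Any $k$-cycle $z=\sum c_\sigma\sigma$ satisfies $\sum c_\sigma z_\sigma=z-h(\partial z)=z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanish}]
We induct on $k$. The case $k=-1$ says only that $[m]$ is nonempty. Let $k\ge0$ and $q=(p/2)^{k+1}$. We claim that there is a negligible $\varepsilon$ such that
\begin{equation}\label{eq:contract}
\E\,b_k([t+1])\le(1-q)\,\E\,b_k([t])+\varepsilon\qquad\text{for all $m/2\le t<m$.}
\end{equation}
Iterating this gives $\E\,b_k([m])\le e^{-q\lfloor m/2\rfloor}n^{k+1}+m\varepsilon$, which is negligible since $qm=\omega(\log n)$.

To prove \eqref{eq:contract}, we generate the neighborhood of the vertex $t+1$ in $[t]$ as a union $N=A\cup B$. Each vertex of $[t]$ is put in $A$ with probability $p/(2-p)\ge p/2$ and in $B$ with probability $p/2$. These choices are independent of each other and of the graph on $[t]$. Each vertex then lies in $N$ with probability exactly $p$.

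By Chernoff's inequality, $|A|\ge mp/8$ except with negligible probability. Fix such an $A$, and fix $B$. Any given set $U$ with $A\subseteq U\subseteq[t]$ induces a copy of $G(|U|,p)$, and $|U|p^k\ge mp^{k+1}/8=\omega(\log n)$. So the induction hypothesis applies to $U$ in every degree below $k$. A union bound over $O(n^k)$ sets shows that, except with negligible probability (uniformly in $t$),
\begin{enumerate}
\item[(a)] $\tH_{|\tau|-1}(A\cup\tau)=0$ for every $\tau\subseteq[t]$ with $|\tau|\le k$, and
\item[(b)] $\tH_{k-1}(N)=0$.
\end{enumerate}

Now condition instead on $A$ and on the graph on $[t]$, leaving $B$ random. This determines whether (a) holds; suppose that it does. By Lemma \ref{lem:span} we can fix a basis of $\tH_k([t])$ consisting of classes $[z_\sigma]$. If $\sigma\subseteq B$, which happens with probability $q$, then $z_\sigma$ lies in $\Delta(N)$, so its class is in the image of $\iota\colon\tH_k(N)\to\tH_k([t])$. The conditional expectation of $\rank\iota$ is therefore at least $q\,b_k([t])$.

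Finally, take expectations in \eqref{eq:step} with $W=[t+1]$ and $v=t+1$. All its terms are at most $n^{k+1}$, so the events on which (a) or (b) fails contribute a negligible amount. This proves \eqref{eq:contract}.
\end{proof}

\subsection{Depth and extremal Betti numbers}

\begin{proof}[Proof of Corollary \ref{cor:depth}]
The Auslander--Buchsbaum formula $\depth(R/I_G)=n-\pdim(R/I_G)$ gives the depth. The entry $\beta_{n-(d+1),n}=b_d([n])$ is w.h.p.\ nonzero by Lemma \ref{lem:nonzero}. By Theorems \ref{thm:reg} and \ref{thm:pdim} it lies in the last nonzero row and the last nonzero column, so it is the only extremal entry.
\end{proof}

\section{Distribution of Betti numbers}\label{sec:rows}

Theorem \ref{thm:rows} requires a bound on the expected Betti numbers of sparse complexes. For this we add a quantitative statement to Lemma \ref{lem:witness}.

\begin{lemma}\label{lem:bounded}
Let $j\ge0$. If $W$ contains no large $j$-witness, then $b_j(W)\le L^{j+1}$.
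\end{lemma}

\begin{proof}
For $j=0$ the hypothesis says that $|W|\le L$. For $j\ge1$, let $U$ be the union of the small $j$-witnesses in $W$, added one at a time. Every partial union induces minimum degree at least $2j$, so the first one with more than $L$ vertices would be a large $j$-witness. Hence $|U|\le L$. By Lemma \ref{lem:witness}, $b_j(W\setminus U)=0$. Now restore the vertices of $U$ one at a time. By \eqref{eq:cone}, their neighborhoods in $W$ contain no large $(j-1)$-witness. By \eqref{eq:step} and induction, each vertex raises $b_j$ by at most $L^j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rows}]
Put $m=i+k$, $j=k-1$ and $p=n^{-\alpha}$. By Hochster's formula, $\overline\beta_{i,i+k}$ is the average of $b_j(W)$ over the $m$-subsets $W$ of $[n]$. Each of these induces a copy of $G(m,p)$.

Suppose that $j\alpha<\gamma<(j+1)\alpha$, and fix $C>0$. By Lemma \ref{lem:nonzero}, the expected proportion of sets $W$ with $b_j(W)<2C$ tends to $0$. So w.h.p.\ this proportion is below $1/2$, and then $\overline\beta_{i,i+k}\ge C$.

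In the other cases it suffices, by Markov's inequality, to show that $\E\,b_j([m])\to0$. For $\gamma>(j+1)\alpha$ this follows from Theorem \ref{thm:vanish}. For $\gamma<j\alpha$, put $x=mp^j=O(n^{\gamma-j\alpha})$. A union bound as in Section \ref{sec:reg} shows that $[m]$ contains a small $j$-witness with probability $O(x)$, and a large one with probability $O(x^Lp^{-j^2})$. Lemmas \ref{lem:witness} and \ref{lem:bounded} give
\[\E\,b_j([m])\le L^{j+1}\cdot O(x)+n^{j+1}\cdot O(x^Lp^{-j^2}),\]
which tends to $0$ if the constant $L$ is large enough.
\end{proof}

\section{Further consequences and open questions}\label{sec:further}

\subsection{Integer coefficients}

Kahle \cite{K14} found the sharp vanishing threshold for $\tH_k(\Delta(n,p);\Q)$, and DeMarco, Hamm and Kahn \cite{DHK} did the same for $\tH_1(\Delta(n,p);\Z/2)$. Over $\Z$, the best earlier result we know of requires $p$ to be above $n^{-1/(2k+1)}$ \cite{K09}. The proof of Theorem \ref{thm:vanish} reaches the correct exponent $1/(k+1)$ once dimension is replaced by the logarithm of the order. As in \cite{HKPint}, the extra input is a bound on torsion.

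\begin{theorem}\label{thm:integer}
Fix $k\ge-1$. If $m\le n$ and $mp^{k+1}=\omega(\log n)$, then $\tH_k(\Delta(m,p);\Z)=0$ except with negligible probability.
\end{theorem}

\begin{proof}
We induct on $k$, the case $k=-1$ being trivial, and keep the notation from the proof of Theorem \ref{thm:vanish}. The sequence \eqref{eq:mv} and Lemma \ref{lem:span} are valid over $\Z$. By induction, (a) and (b) hold over $\Z$ except with negligible probability.

For $m/2\le t\le m$ let $\Gamma_t=\tH_k(\Delta([t]);\Z)$. By Theorem \ref{thm:vanish} over $\Q$, this group is finite except with negligible probability. Put $\lambda_t=\log_2|\Gamma_t|$ if it is finite, and $\lambda_t=0$ otherwise. Let $r\le n^{k+1}$ be the rank of the boundary matrix $\partial_{k+1}$. A finite $\Gamma_t$ lies in the torsion subgroup of the cokernel of this matrix, whose order is the greatest common divisor of the $r\times r$ minors. Hadamard's inequality bounds these minors by $(k+2)^{r/2}$. Hence $\lambda_t=O(n^{k+1})$ always.

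Condition on $A$ and on the graph on $[t]$, and suppose that (a) holds and $\Gamma_t$ is finite. List the $k$-dimensional faces as $\sigma_1,\dots,\sigma_f$, and let $F_s$ be the subgroup generated by $[z_{\sigma_1}],\dots,[z_{\sigma_s}]$. Thus $F_0=0$ and $F_f=\Gamma_t$. Let $K$ be the image of $\iota$. If $\sigma_s\subseteq B$, then $K\cap F_s$ maps onto $F_s/F_{s-1}$ with kernel $K\cap F_{s-1}$. Therefore
\[\log_2|K|\ge\sum_{s\,:\,\sigma_s\subseteq B}\log_2|F_s/F_{s-1}|,\]
and the right side has conditional expectation $q\lambda_t$. When (b) holds, \eqref{eq:mv} gives $\Gamma_{t+1}\cong\Gamma_t/K$. So \eqref{eq:contract} holds with $\lambda_t$ in place of $b_k([t])$, and $\E\lambda_m$ is negligible. If $\Gamma_m$ is finite and nonzero then $\lambda_m\ge1$, so Markov's inequality finishes the proof.
\end{proof}

This yields Kahle's bouquet of spheres conjecture \cite[Conjecture 5.2]{K14}. Malen \cite{Malen} had already reduced that conjecture to the vanishing of integer homology below degree $d$.

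\begin{corollary}
Fix $d\ge3$ and $\alpha\in(1/(d+1),1/d)$. Then w.h.p.\ $\Delta\sim\Delta(n,n^{-\alpha})$ has the homotopy type of a wedge of $d$-spheres.
\end{corollary}

\begin{proof}
Each of the following statements holds w.h.p. By Theorem \ref{thm:integer}, $\tH_j(\Delta;\Z)=0$ for $j<d$. By the proof of Theorem \ref{thm:reg} the graph has no $(d+1)$-witness, so Lemma \ref{lem:witness} shows that the homology above degree $d$ vanishes over all fields at once. By universal coefficients, $\tH_j(\Delta;\Z)=0$ for $j>d$ and $\tH_d(\Delta;\Z)$ is free. Finally, $\Delta(n,p)$ is simply connected when $np^3-3\log n\to\infty$ \cite[Theorem 3.4]{K09}, and this applies because $\alpha<1/3$. By the theorems of Hurewicz and Whitehead, a simply connected complex with this homology is homotopy equivalent to a wedge of $d$-spheres.
\end{proof}

\subsection{Sharp thresholds}

Our argument loses a constant factor in each degree, so it does not recover the sharp thresholds of \cite{K14} and \cite{DHK}. Kahle's conjecture that $\tH_k(\Delta(n,p);\Z)$ vanishes w.h.p.\ as soon as $np^{k+1}\ge(k/2+1+\delta)\log n$, for fixed $k\ge1$ and $\delta>0$, is not settled here; see \cite[Conjecture 1.1]{DHK}. It would be interesting to know whether adding one vertex at a time can reach this constant.

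\begin{thebibliography}{99}

\bibitem{BC} T.~B\i y\i ko\u{g}lu and Y.~Civan, \emph{Castelnuovo--Mumford regularity of graphs}, arXiv:1503.06018.

\bibitem{DHS} H.~Dao, C.~Huneke and J.~Schweig, \emph{Bounds on the regularity and projective dimension of ideals associated to graphs}, arXiv:1110.2570.

\bibitem{DHK} B.~DeMarco, A.~Hamm and J.~Kahn, \emph{On the triangle space of a random graph}, arXiv:1207.6717.

\bibitem{DN} A.~Dochtermann and A.~Newman, \emph{Random subcomplexes and Betti numbers of random edge ideals}, arXiv:2104.12882.

\bibitem{EY} D.~Erman and J.~Yang, \emph{Random flag complexes and asymptotic syzygies}, arXiv:1706.01488.

\bibitem{Garland} H.~Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. (2) \textbf{97} (1973), 375--423.

\bibitem{HKPint} C.~Hoffman, M.~Kahle and E.~Paquette, \emph{The threshold for integer homology in random $d$-complexes}, arXiv:1308.6232.

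\bibitem{HKPgap} C.~Hoffman, M.~Kahle and E.~Paquette, \emph{Spectral gaps of random graphs and applications}, Int. Math. Res. Not. IMRN (2021), 8353--8404.

\bibitem{JLR} S.~Janson, T.~\L uczak and A.~Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.

\bibitem{K09} M.~Kahle, \emph{Topology of random clique complexes}, Discrete Math. \textbf{309} (2009), 1658--1671.

\bibitem{K14} M.~Kahle, \emph{Sharp vanishing thresholds for cohomology of random flag complexes}, Ann. of Math. (2) \textbf{179} (2014), 1085--1107.

\bibitem{Malen} G.~Malen, \emph{Collapsibility of random clique complexes}, arXiv:1903.05055.

\bibitem{MS} E.~Miller and B.~Sturmfels, \emph{Combinatorial Commutative Algebra}, Graduate Texts in Mathematics 227, Springer, 2005.

\end{thebibliography}

\end{document}
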